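\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\co}{\colon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\smin}{\smallsetminus}
\newcommand{\uli}{\underline}
\newcommand{\vep}{\varepsilon}
\newcommand{\id}{\textup{id}}
\newcommand{\emb}{\textup{emb}}
\newcommand{\imap}{\textup{imap}}
\newcommand{\rmap}{\mathbb R\textup{map}}
\newcommand{\config}{\mathsf{con}}
\newcommand{\fin}{\mathsf{Fin}}
\newcommand{\man}{\mathsf{Man}}
\newcommand{\disc}{\mathsf{Disc}}
\newcommand{\hdim}{\textup{hdim}}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator*{\holim}{holim}

\title[Disjunction and configuration categories]{Multiple disjunction and configuration categories of topological manifolds}
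\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space of locally flat embeddings of one topological manifold in another is weakly equivalent to the derived space of maps between their configuration categories, provided only that the codimension is at least three. No smoothability is assumed, and dimension four is allowed. The main step is a multiple disjunction theorem for topological manifolds, with the same estimates as the smooth theorem of Goodwillie and Klein. It implies that topological embedding calculus converges in handle codimension at least three for every target manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Locally flat embeddings and configuration categories}
The configuration category $\config(M)$ of a manifold $M$ is an $\infty$-category over the category $\fin$ of finite sets. It records the configuration spaces of $M$ and the ways in which points can collide. For smooth manifolds $M^m$ and $N^n$ with $n-m\ge3$, the main theorem of Boavida de Brito and Weiss \cite[Thm.~1.1]{BW18} recovers the space of smooth embeddings $M\to N$ from $\rmap_\fin(\config(M),\config(N))$ by a homotopy pullback which supplies the tangential data.

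Configuration categories are defined for all topological manifolds, and they are functorial for injective continuous maps. Our main result says what their mapping spaces are in that generality. Throughout, $\emb(M,N)$ is the space of \emph{locally flat topological} embeddings.

\begin{thm}\label{thm-main}
Let $M^m$ and $N^n$ be topological manifolds without boundary. If $n-m\ge3$, then the map
\[
\emb(M,N)\lra \rmap_\fin(\config(M),\config(N))
\]
is a weak equivalence.
\end{thm}

The closest earlier results are these. Boavida de Brito and Weiss \cite[Thm.~1.1]{BW24} prove the case $M=\RR^m$, $N=\RR^n$, $n\ge5$ by a torus trick; we use that case as an input. Combined with a convergence theorem of Krannich and Kupers \cite{KK}, it gives the statement for \emph{smoothable} $N$ of dimension at least five, as noted in \cite[\S1]{BW24}. Theorem~\ref{thm-main} removes both restrictions on $N$.

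The bound on the codimension cannot be lowered for any $m\ge1$. A local knot in $S^m\subset\RR^{m+2}$ can be shrunk away through injective maps, so that configuration categories do not detect it; compare \cite[Rem.~6.6]{BW18}.

\subsection{Convergence and multiple disjunction}
The obstacle to theorem~\ref{thm-main} has been the convergence of embedding calculus for targets which are not smoothable. Kupers singles this out in \cite[\S4]{Ku}, and his problem~4.3 asks for a new proof of convergence which also works outside the smooth category. We prove the following. The subscript $\partial$ indicates a boundary condition along a closed manifold $L$, which may be empty.

\begin{thm}\label{thm-conv}
Let $N$ be any topological $n$-manifold. Let $M$ be built from a collar on $L$ by attaching finitely many handles of index $\le q$, where $q\le n-3$. Then for $k\ge1$ the map
\[
\emb_\partial(M,N)\lra T_k\emb_\partial(M,N)
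\]
is $(k(n-q-2)+1-q)$-connected.
\end{thm}

Here $\dim(M)$ can be as large as $n$. The estimate is that of the smooth theorem of Goodwillie, Klein and Weiss \cite{GW,GK15}. As in the smooth case, it comes from a statement about cubes.

\begin{thm}\label{thm-cube}
Let $M$ be a compact manifold obtained from $M_\emptyset$ by attaching disjoint handles $H_0,\dots,H_r$ of indices $q_i\le n-3$, where $r\ge1$. For $S\subset\{0,\dots,r\}$ put $M_S=M_\emptyset\cup\bigcup_{i\in S}H_i$. For any topological $n$-manifold $N$, the cube $S\mapsto\emb_\partial(M_S,N)$ is $\big(3-n+\sum_i(n-q_i-2)\big)$-cartesian.
\end{thm}

The smooth version \cite{GK15} rests on disjunction theorems for concordance embeddings \cite{Go90} and Poincar\'e embeddings \cite{GK08}, joined by surgery theory. Krannich and Kupers obtain topological convergence from smooth convergence by smoothing theory, which accounts for their hypotheses. Our proof for $n\ge5$ is a direct deformation of families of embeddings. It does not use the smooth theorem, and it also yields disjunction in the smooth and PL categories (remark~\ref{rem-cat}).

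The method has several ancestors. Reparametrizing a cube along coordinate lines goes back to the elementary proof of homotopy excision in \cite{DKP}. Chains of coincidences, in which each link costs $n-q-2$ dimensions, are familiar from sunny collapsing \cite{Hu,Go90}. We also use a corrugation in the spirit of \cite{Gr}.

\subsection{Further consequences}
\subsubsection*{Low codimensions.}
Write $\Phi(M)=\rmap_\fin(\config(M),\config(N))$. The homotopy cartesian square of \cite[Cor.~5.2]{BW18} has a topological counterpart, in which only the handle dimension of $M$ is restricted.

\begin{thm}\label{thm-square}
Let $M^m$ and $N^n$ be topological manifolds without boundary, $m\le n$. If $\hdim(M)\le n-3$ or $m\le n-3$, then the following square is homotopy cartesian:
\begin{equation}\label{eqn-square}
\begin{gathered}
\xymatrix@R=16pt{
\emb(M,N)\ar[r]\ar[d] & \Phi(M)\ar[d]\\
T_1\emb(M,N)\ar[r] & T_1\Phi(M).
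}
\end{gathered}
\end{equation}
\end{thm}

The lower terms are spaces of sections over $M$, with fibers $\emb(\RR^m,N)$ and $\Phi(\RR^m)$.

\subsubsection*{Operads.}
By theorem~\ref{thm-main} and \cite[Thm.~1.2]{BW18}, the equivalence
\[
\emb(\RR^m,\RR^n)\simeq\rmap(E_m,E_n)
\]
of \cite{BW24}, where $E_m$ is the little $m$-disks operad, extends to the remaining case $(m,n)=(1,4)$. Salvatore and Turchin \cite{ST} proved the PL analogue of that case.

\subsection*{Outline}
Section~\ref{sec-gp} fixes conventions and proves a general position statement. Section~\ref{sec-cut} shows how to stop an isotopy on one part of a disk while it continues on another. In section~\ref{sec-disj} this is applied once for each direction of a cube, and theorem~\ref{thm-cube} follows. Section~\ref{sec-calc} deduces the other theorems. Two steps need a separate argument when $n=4$; they are in section~\ref{sec-four}. The appendix contains a postponed smoothing lemma.

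\section{Families and general position}\label{sec-gp}
\subsection{Conventions}
Manifolds are topological unless we say otherwise, and each is given a metric. We write $I=[0,1]$. A \emph{family} is a continuous family parametrized by a cube. An ambient \emph{isotopy} $(\theta^u)_{u\in I}$ has $\theta^0=\id$. For cubical diagrams we follow \cite{Go92}.

A $j$-simplex of $\emb(M,N)$ is an injective map $\Delta^j\times M\to\Delta^j\times N$ over $\Delta^j$ which extends, locally in the source, to an open embedding of $\Delta^j\times M\times\RR^{n-m}$ over $\Delta^j$. A boundary condition consists of a closed $(m-1)$-manifold $L$ and a germ along $L$ of a locally flat embedding $L\times[0,1)\to N$ meeting $\partial N$ exactly in $L$. If $L$ is a collared union of boundary components of $M$, then $\emb_\partial(M,N)$ consists of the embeddings which extend this germ and take $M\smin L$ to the interior of $N$. The rest of $\partial M$ is called the free boundary. We delete it, or attach an open collar to it, as convenient.

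Two foundational facts will be used repeatedly.

\begin{itemize}
\item[(A)] \emph{Deformation} \cite[Thm.~5.1]{EK}. Let $C\subset U\subset N$ with $C$ compact and $U$ open. To each open embedding $\phi\co U\to N$ near the inclusion one can assign, continuously in $\phi$, an isotopy $\hat\phi^u$ supported in a fixed compact subset of $U$, with $\hat\phi^1=\phi$ on $C$. The inclusion is assigned the constant isotopy. Given a closed set and a neighborhood of it, one can arrange that $\hat\phi^u$ is the identity on the closed set whenever $\phi$ is the identity on the neighborhood.
\item[(B)] \emph{Isotopy extension} \cite{EK}, \cite[\S6]{Si}, \cite{La}. Let $A_0\subset A$ be compact subsets of $M$. Let $e_b^u$ be a locally flat family of embeddings of a neighborhood of $A$ in $N$, independent of $(b,u)$ near $A_0$. Let $O\subset\intr N$ be an open set containing all images of $A\smin A_0$. Then there is a family of isotopies $\theta_b^u$ with compact support in $O$ such that $e_b^u=\theta_b^ue_b^0$ near $A$.
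\end{itemize}

A \emph{flat disk} in $N$ is the subset $D^p\times0$ of some chart $\RR^p\times\RR^{n-p}\subset N$. The image of $D^p$ under a locally flat embedding of $\RR^p$ is a flat disk: shrink it radially and apply (B).

\subsection{Generic maps}
Fix pairwise disjoint flat disks $Q_0,\dots,Q_r$ in an $n$-manifold $N$. The list may be empty.

\begin{defn}\label{defn-generic}
Let $Y\subset\RR^d$ and let $f\co Y\to N$ be a map. A \emph{pattern} consists of a surjection $v\co E\to V$ of finite sets, a label $Q(z)\in\{N,Q_0,\dots,Q_r\}$ for each $z\in V$, and an affine subspace $\Lambda\subset(\RR^d)^E$ defined over $\mathbb Q$. Its \emph{expected dimension} is
\[
\dim\Lambda-n|E|+\sum_{z\in V}\dim Q(z).
\]
An \emph{occurrence} of the pattern is a tuple $(y_e)\in\Lambda$ of distinct points of $Y$ such that $f(y_e)$ depends only on $v(e)$ and lies in $Q(v(e))$. We call $f$ \emph{generic} if no pattern of negative expected dimension occurs.
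\end{defn}

There are only countably many patterns. The restriction of a generic map to a coordinate subspace is generic.

\begin{prop}\label{prop-gp}
Suppose $n\ge5$. Let $W\subset\RR^n$ be bounded and open, and let $B$ be a cube. Let $\Psi_b\co W\to N$ be a family such that $(z,b)\mapsto(\Psi_b(z),b)$ is a local homeomorphism $W\times B\to N\times B$. Then there are arbitrarily small families of isotopies $\theta_b^u$ of $\RR^n$, equal to the identity outside $W$, such that $(z,b)\mapsto\Psi_b\theta_b^1(z)$ is generic on $W\times B$.
\end{prop}

\begin{proof}
The group $\Theta$ of all families of isotopies which are the identity outside $W$ is completely metrizable in the uniform topology. Fix a pattern of negative expected dimension. Its tuples of distinct points in $\Lambda\cap(W\times B)^E$ form a countable union of compact sets. For such a compact set $K$, let $\Theta_K\subset\Theta$ consist of the elements for which $K$ contains no occurrence. It is open. By Baire's theorem it suffices to show that it is dense.

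Fix $\theta\in\Theta$. By compactness it is enough to find, for each $y\in K$, a compact neighborhood $K'$ of $y$ and an open neighborhood $\Theta'$ of $\theta$ in which $\Theta_{K'}$ is dense. This is clear if $y$ is not an occurrence for $\theta$. Suppose that it is one. For each $z\in V$ choose a chart about the corresponding point of $N$, in which $Q(z)$ lies in a linear subspace of its own dimension.

Choose disjoint neighborhoods $U_e\times D_e$ of the points $y_e$, with $U_e$ an open ball and $D_e$ a cube. If these and $\Theta'$ are small enough, then for $\zeta\in\Theta'$ and $b\in D_e$ the map $\phi_{e,b}=\Psi_b\zeta_b^1|U_e$ is an open embedding into the chart for $v(e)$. Choose smaller neighborhoods $C_e\times D'_e$, both factors being cubes, and put $K'=\Lambda\cap\prod_e(C_e\times D'_e)$.

A family over $D_e$ of small compactly supported isotopies of $U_e$ determines a small element of $\Theta$: replace $u$ by $\chi(b)u$, where $\chi$ is a bump function equal to $1$ on $D'_e$. We modify a given $\zeta\in\Theta'$ twice by composing with such elements.

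First, every open embedding of a ball in $\RR^n$ is isotopic through open embeddings to a linear one, by the stable homeomorphism theorem \cite{Ki}. As $D_e$ is contractible, the family $\phi_{e,b}$ is therefore homotopic to a constant linear family. By lemma~\ref{lem-smooth}, an arbitrarily small modification makes $\phi_e$ smooth near $C_e\times D'_e$.

Second, by (A) we can replace $\phi_{e,b}$ by $\phi_{e,b}+a_e$ on $C_e$, for any small vectors $a_e\in\RR^n$. If after that $y'\in K'$ is an occurrence, then $a_e=c_{v(e)}-\phi_e(y'_e)$ for certain points $c_z\in Q(z)$. So $(a_e)$ lies in the image of a smooth map from a manifold of dimension $\dim\Lambda+\sum_z\dim Q(z)<n|E|$. Almost every choice of $(a_e)$ avoids this image.
\end{proof}

\section{Cutting off an isotopy}\label{sec-cut}
\subsection{Preview}
Let $h_t$ be an isotopy of a disk $P$. We would like to let the time depend on the point, that is, to form $x\mapsto h_{\tau(x)}(x)$. This map is injective if $\tau(x)=\tau(x')$ whenever the tracks of $x$ and $x'$ meet. For a generic isotopy in codimension at least three, the meeting of tracks generates an equivalence relation whose classes have bounded size. There are then many such functions $\tau$. To ensure local flatness as well, we first make $P$ circle rapidly in its normal directions, so that the tracks sweep out an immersion.

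\subsection{Statement and proof}\label{subsec-cut}
Fix a flat disk $P=D^p\times0$ in $N$, and write the points of its chart as $(x,w)\in\RR^p\times\RR^{n-p}$. Fix an open set $O\subset N$ with $O\cap P=\intr P$. Let $G$ be the simplicial group of homeomorphisms of $N$ with compact support in $O$. The members of a family in $G$ are required to have a common compact support.

For a map $f\co P\times I\times B\to N$, the \emph{track} of $(x,b)\in P\times B$ is $f(x,I,b)$. A \emph{chain} of length $l\ge0$ is a sequence $(x_0,b),\dots,(x_l,b)$ in which consecutive terms have intersecting tracks. For a family $h_{t,b}$ in $G$ these words refer to the map $f(x,t,b)=h_{t,b}(x)$.

\begin{prop}\label{prop-cut}
Suppose $n\ge5$ and $1\le p\le n-3$. Let $B$ be a cube of dimension $d$, and let $h$ be a family in $G$ parametrized by $I\times B$. Let $Y_0,Y_1\subset P\times B$ be closed sets which are not joined by any chain of length $\le d+n$.

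Then for every $\vep>0$ there are a continuous function $\lambda\co P\times B\to I$, equal to $0$ on $Y_0$ and to $1$ on $Y_1$, and a homotopy $(h^u)_{u\in[-1,1]}$ of families in $G$ with $h^{-1}=h$, such that for all $x\in P$
\[
\textup{dist}\big(h^u_{t,b}(x),\,h_{\tau,b}(x)\big)<\vep,\qquad\text{where }\tau=t+\max(u,0)\,\lambda(x,b)\,(1-t).
\]
\end{prop}

It will be important that the bound $d+n$ does not depend on $h$.

\begin{proof}
\emph{Step 1: corrugation.} Choose an open set $O'$, with compact closure in $O$, which contains the support of $h$. Choose $\rho\co\RR^p\to I$, with support in $\intr P$, equal to $1$ on an open neighborhood $R$ of $P\cap\overline{O'}$. Take $a>0$ so small that $\textup{supp}(\rho)\times\{|w|\le2a\}\subset O$ and that the compact set
\[
R_0=\{x\in P\mid (x,w)\in\overline{O'}\text{ for some }w\text{ with }|w|\le2a\}
\]
is contained in $R$. For a large integer $\nu$ put
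\[
\omega(t)=(a\cos2\pi\nu t,\;a\sin2\pi\nu t,\;0,\dots,0)\in\RR^{n-p}.
\]

We suppress $b$ for a moment. For $0\le j<\nu$ and $u\in I$, the homeomorphism $h_{j/\nu}^{-1}h_{(j+u)/\nu}$ is close to the identity. Apply (A) to it, with $U=\{w_1<0\}$ and $C=P\times\{|w+\omega(0)|\le a/2\}$. This gives a factorization
\[
h_{j/\nu}^{-1}\,h_{(j+u)/\nu}=\alpha_{j,u}\,\beta_{j,u}
\]
in which $\alpha_{j,u}$ is supported in $U$ and $\beta_{j,u}$ is the identity on $C$. Both factors are continuous in $(u,b)$, and both are the identity for $u=0$ and outside $O'$. They tend uniformly to the identity as $\nu\to\infty$.

Let $\chi_1,\chi_2\co I\to I$ be continuous functions which rise from $0$ to $1$ on $[0,\frac1{100}]$ and on $[\frac{50}{100},\frac{51}{100}]$ respectively, and are locally constant elsewhere. Define
\[
g_{(j+u)/\nu}=h_{j/\nu}\,\alpha_{j,\chi_1(u)}\,\beta_{j,\chi_2(u)},
\]
and extend $g_t$ constantly to $t\notin I$. Deforming $\chi_1$ and $\chi_2$ linearly to the identity of $I$ gives a small homotopy between $g$ and $h$.

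Let $Z=P\times(-1,2)\times\{y\in\RR^{n-p-1}\mid|y|<a/8\}$. Wind this around the circle by
\[
\xi(x,t,y)=\big(x,\;(a+y_1)\cos2\pi\nu t,\;(a+y_1)\sin2\pi\nu t,\;y_2,\dots,y_{n-p-1}\big),
\]
so that $\xi(x,t,0)=(x,\omega(t))$. With $\delta=1/(100\nu)$ we have
\begin{equation}\label{eqn-frozen}
g_{t',b}\,\xi(x,t,y)=g_{t,b}\,\xi(x,t,y)\qquad\text{if }|t-t'|<\delta.
\end{equation}
Indeed, if the factor $\alpha$ varies between the times $t$ and $t'$, then $\xi(x,t,y)$ lies outside $U$. If the factor $\beta$ varies, then $\xi(x,t,y)$ lies in $C$.

Put $\Psi_b(x,t,y)=g_{t,b}\,\xi(x,t,y)$. By (\ref{eqn-frozen}), $\Psi_b$ agrees with the embedding $g_{t_0,b}\,\xi$ on each slab $\{|t-t_0|<\delta\}$ of $Z$. The set $W=\xi^{-1}(O')$ is open in $\RR^n$. The map $\Psi_b$ takes $W$ into $O'$ and agrees with $\xi$ outside $W$.

\smallskip
\emph{Step 2: general position.} Apply proposition~\ref{prop-gp} to $\Psi$ on $W$, with $\theta$ moving points by less than $\delta/2$. Put
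\[
\Psi^u_b=\Psi_b\,\theta_b^u,\qquad \psi(x,t,b)=\Psi^1_b(x,t,0).
\]
Each $\Psi_b^u$ is an embedding on each slab $\{|t-t_0|<\delta/2\}$. If $\psi(x,t,b)=\psi(x',t',b)$ with $x\ne x'$, then $(x,t,0)$ and $(x',t',0)$ both lie in $W$, where genericity holds.

By choosing first $a$, then $1/\nu$, then $\theta$ small, we can make $\psi$ uniformly as close as we like to $(x,t,b)\mapsto h_{t,b}(x)$. By compactness we may therefore assume that no $\psi$-chain of length $\le d+n$ joins $Y_0$ to $Y_1$.

\smallskip
\emph{Step 3: the function $\lambda$.} Call two points of $P\times B$ equivalent if they are joined by a $\psi$-chain. We claim that every class has fewer than $d+n$ elements.

Take $l\ge2$ distinct points $(x,b)$ which form the vertices of a tree, adjacent vertices having intersecting tracks. For each edge of the tree select points $(x,t,b)$ and $(x',t',b)$ with the same image. Let $E$ be the set of selected points and let $V=\psi(E)$. Then $|E|\ge2|V|$. We can regard $E$ as the edge set of a connected bipartite graph, whose vertices are the $l$ given points and the elements of $V$. Hence $|E|-|V|\ge l-1$.

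The tuple $E$ lies in a rational affine subspace of dimension $d+pl+|E|$, since there is one value of $b$ and there are $l$ values of $x$. Genericity gives
\begin{align*}
0&\le d+pl+|E|-n|E|+n|V|\\
&=d+pl-(n-2)(|E|-|V|)-(|E|-2|V|)\\
&\le d+n-2-(n-p-2)\,l.
\end{align*}
Since $n-p-2\ge1$, the claim follows.

So equivalent points are joined by chains of length $\le d+n$. The equivalence relation is therefore closed, and the quotient of $P\times B$ is compact Hausdorff. The images of $Y_0$ and $Y_1$ in it are disjoint. Urysohn's lemma provides a function $\lambda$ with the required values which is constant on equivalence classes.

\smallskip
\emph{Step 4: the homotopy.} Let $\xi_t^{-1}$ be the local inverse of $\xi$ which takes $(x,\omega(t))$ to $(x,t,0)$. Given $u\in I$, $b\in B$ and a continuous function $\tau\co P\to I$, define a map on a neighborhood of $P$ by
\[
F(x,w)=\begin{cases}
\Psi^u_b\,\xi^{-1}_{\tau(x)}\big(x,\;\omega(\tau(x))+w\big)&\text{if }x\in R,\\
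\big(x,\;\rho(x)\,\omega(\tau(x))+w\big)&\text{if }x\notin R_0.
\end{cases}
\]
The formulae agree for $x\in R\smin R_0$. The second one is the identity near $\partial P$, and is read as the identity for $x\notin P$. The map $F$ takes $\intr P$ into $O$.

Near a point $(x_0,0)$ with $x_0\in R$, we can replace $\xi^{-1}_{\tau(x)}$ by the fixed branch $\xi^{-1}_{\tau(x_0)}$. So $F$ is locally a shear followed by an open embedding. Hence it is a local homeomorphism near $P$, uniformly in compact families.

We use $F$ in two cases: $\tau$ is constant; or $u=1$ and $\tau$ is constant on the equivalence classes over $b$. In both cases $F$ is injective on $P$. For suppose $F(x,0)=F(x',0)$. If this point is outside $O'$, its first coordinate shows that $x=x'$. Otherwise $x,x'\in R$ and
\[
\Psi^u_b(x,\tau(x),0)=\Psi^u_b(x',\tau(x'),0).
\]
In either case this forces $\tau(x)=\tau(x')$, and then $x=x'$ by injectivity on slabs. So $F$ is an open embedding near $P$, again uniformly in compact families.

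Now concatenate the following four homotopies of germs along $P$, each parametrized by $(t,b)$ and by $u\in I$:
\begin{enumerate}
\item the homotopy from $h$ to $g$;
\item $(x,w)\mapsto g_{t,b}(x,\,u\rho(x)\omega(t)+w)$;
\item the maps $F$ formed with $\Psi^u$ and the constant function $\tau=t$;
\item the maps $F$ formed with $\Psi^1$ and $\tau(x)=t+u\lambda(x,b)(1-t)$.
\end{enumerate}
The end of (2) is the start of (3) by (\ref{eqn-frozen}). The first three move the points of $P$ as little as we like; we run them during $[-1,0]$. The fourth takes $x$ to $\psi(x,\tau(x),b)$, which is close to $h_{\tau(x),b}(x)$. By (B), the concatenation is induced by a homotopy in $G$ starting at $h$.
\end{proof}

\section{Multiple disjunction}\label{sec-disj}
\subsection{Formulation with homeomorphisms}
Keep $N$, $P$, $O$ and $G$ as in section~\ref{subsec-cut}. Let $Q_0,\dots,Q_r$ be pairwise disjoint flat disks of dimensions $q_i$, where $r\ge0$. Assume $Q_i\cap\partial P=\emptyset$ and $O\cap Q_i=\intr Q_i$. Let $G_i\subset G$ consist of the $g$ with $g(P)\cap Q_i=\emptyset$, and put $G_S=\bigcap_{i\in S}G_i$.

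\begin{thm}\label{thm-disj}
If $p\le n-3$ and all $q_i\le n-3$, then the cube $S\mapsto G_S$ is $c$-cartesian, where
\[
c=1-p+\sum_{i=0}^r(n-q_i-2).
\]
\end{thm}

If $p=0$, the cube is pulled back from $S\mapsto O\smin\bigcup_{i\in S}Q_i$ along the evaluation fibration $G\to O$. The theorem is then the higher Blakers--Massey theorem \cite[\S2]{Go92}. From now on $p\ge1$.

Call a family $h_{t,\sigma}$ in $G$, with $(t,\sigma)\in I^r\times I^s$, \emph{admissible} if
\begin{itemize}
\item[(a)] $h_{t,\sigma}\in G_i$ whenever $t_i=0$, for $i=1,\dots,r$;
\item[(b)] $h_{t,\sigma}\in G_0$ whenever some $t_i$ is $1$;
\item[(c)] $h_{t,\sigma}$ belongs to all $G_i$ whenever $\sigma\in\partial I^s$.
\end{itemize}
These are open conditions on the map $f(x,t,\sigma)=h_{t,\sigma}(x)$, defined on $P\times I^r\times I^s$.

The homotopy limit of the punctured cube is the space of maps $\Delta^r\to G$ which take the $i$-th face to $G_i$. A radial homeomorphism $I^r\cong\Delta^r$ turns these conditions into (a) and (b). So the theorem asserts that for $s\le c$ every admissible family is homotopic, through admissible families, to one with values in $\bigcap_iG_i$.

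It suffices to reach a family with values in $G_0$. For such a family the homotopy $h_{ut,\sigma}$ is admissible, and $h_{0,\sigma}$ belongs to all $G_i$.

In the rest of this proof we assume $n\ge5$; for $n=4$ see section~\ref{subsec-fourdisj}. Fix an admissible family $h$ with $s\le c$. Choose an open set $O'$, with compact closure in $O$, which contains the support of $h$ and the sets $P\cap Q_i$. Apply proposition~\ref{prop-gp}, taking for $W$ the intersection of $O'$ with a bounded neighborhood of $P$ in its chart. After a small admissible homotopy we can then assume that $f$ is generic on $(P\cap O')\times I^r\times I^s$, and that each $h_{t,\sigma}$ is the identity outside $O'$. This $f$ remains fixed.

\subsection{Contracting one direction at a time}
A line in the $t_j$-direction whose image misses $Q_j$ can be contracted to its end $t_j=1$ without harm to (a), (b) and (c). We will do this for $j=1,\dots,r$ in turn, sparing only the lines which are linked to $Q_j$ by a chain. The following sets record what survives.

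Put $\kappa=r+s+n$ and write $t_{>j}=(t_{j+1},\dots,t_r)$. We define compact sets
\[
P\times I^r\times I^s=\Sigma_0\supset\Sigma_1\supset\dots\supset\Sigma_r,\qquad A_j\subset P\times I^{r-j}\times I^s
\]
by induction. Given $\Sigma_{j-1}$, put
\[
\Omega_j(x,b)=\{f(x,t,\sigma)\mid(x,t,\sigma)\in\Sigma_{j-1},\ (t_{>j},\sigma)=b\}
\]
for $x\in P$ and $b\in I^{r-j}\times I^s$. Let $A_j$ consist of the $(x,b)$ for which there are $x=x_0,x_1,\dots,x_l$ in $P$, with $0\le l\le\kappa$, such that consecutive sets in the list
\[
\Omega_j(x_0,b),\ \Omega_j(x_1,b),\ \dots,\ \Omega_j(x_l,b),\ Q_j
\]
intersect. This is compact because $l$ is bounded. Let
\[
\Sigma_j=\{(x,t,\sigma)\in\Sigma_{j-1}\mid t_j=1\text{ or }(x,t_{>j},\sigma)\in A_j\}.
\]
Finally, for $0\le j\le r$, let $\Gamma_j$ be the compact set of all $(x,t_{>j},\sigma,f(x,t,\sigma))$ with $(x,t,\sigma)\in\Sigma_j$. We say that a family $h'$ is \emph{$(j,\vep)$-controlled} if $(x,t_{>j},\sigma,h'_{t,\sigma}(x))$ is within $\vep$ of $\Gamma_j$ for \emph{every} $(x,t,\sigma)\in P\times I^r\times I^s$.

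\begin{lem}\label{lem-control}
For $0\le j\le r$ and $\vep>0$, there is an admissible homotopy from $h$ to a $(j,\vep)$-controlled family.
\end{lem}

\begin{proof}
For $j=0$ take $h$ itself. Let $j>0$. We shall choose a small $\gamma>0$, and then a small $\eta\le\gamma$. By induction, $h$ is admissibly homotopic to a $(j-1,\eta)$-controlled family $h'$.

Regard $t_j$ as the time, and the other coordinates of $(t,\sigma)$ as a point of a cube $B$ of dimension $r+s-1$. Let $Y_0\subset P\times B$ consist of the points whose $h'$-track has distance $\le\eta$ from $Q_j$. Let $Y_1$ consist of the points for which $(x,t_{>j},\sigma)$ has distance $\ge\gamma$ from $A_j$.

If $\eta$ is small enough, no $h'$-chain of length $\le\kappa$ joins $Y_1$ to $Y_0$. Otherwise there would be such families and chains for a sequence $\eta\to0$. Pass to a subsequence where the length $l$ is constant, and where the points of the chain, the parameters and the relevant times converge. Let $x_0,\dots,x_l$ be the limit points and let $b$ be the limit of $(t_{>j},\sigma)$. Since $\Gamma_{j-1}$ is compact, points on the track of the $i$-th term of the chain accumulate only in $\Omega_j(x_i,b)$. So consecutive sets $\Omega_j(x_i,b)$ intersect, and the last one meets $Q_j$. Then $(x_0,b)\in A_j$, although it has distance $\ge\gamma$ from $A_j$. This is a contradiction.

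We can therefore apply proposition~\ref{prop-cut} to $h'$, $Y_0$ and $Y_1$. On $P$, the resulting homotopy approximates the maps obtained from $h'$ by replacing $t_j$ by $\tau=t_j+u\lambda(1-t_j)$, for $u\in I$. These maps satisfy (a), (b) and (c). Indeed, the other coordinates are unchanged, and $t_j=1$ implies $\tau=1$. If $t_j=0$, then either $\tau=0$, or we are outside $Y_0$ and the entire track has distance $>\eta$ from $Q_j$. In each case the distance from the disk to be avoided has a positive lower bound which is independent of $\lambda$. So the homotopy is admissible if the approximation is good enough. We also require it to be better than $\eta$.

Let $h''$ be the family at the end of the homotopy. For each $(x,t,\sigma)$ there is $\tau\in I$ with two properties:
\begin{itemize}
\item[-] $(x,\tau,t_{>j},\sigma,h''_{t,\sigma}(x))$ is within $2\eta$ of $\Gamma_{j-1}$;
\item[-] either $\tau=1$, or $(x,t_{>j},\sigma)$ is within $\gamma$ of $A_j$.
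\end{itemize}
With $\gamma=\eta=0$ these would imply that $(x,t_{>j},\sigma,h''_{t,\sigma}(x))\in\Gamma_j$. By compactness, they imply that $h''$ is $(j,\vep)$-controlled, provided $\gamma$ was chosen small enough in terms of $\vep$ and $f$.
\end{proof}

\subsection{The dimension count}

\begin{lem}\label{lem-count}
The set $f(\Sigma_r)$ is disjoint from $Q_0$.
\end{lem}

\begin{proof}
Suppose that $e_0\in\Sigma_r$ and $f(e_0)\in Q_0$. By (b), all coordinates $t_i(e_0)$ are less than $1$. We will find an occurrence of a pattern of negative expected dimension.

We make a list of points, each entered with a \emph{level} $j$ and belonging to $\Sigma_j$. Begin with $e_0$ at level $r$. Suppose that $e$ has been entered at level $j$. For each $i\le j$ with $t_i(e)<1$, we have $(x(e),t_{>i}(e),\sigma(e))\in A_i$. Choose a sequence $x(e)=x_0,\dots,x_l$ as in the definition of $A_i$, with consecutive terms distinct. Enter at level $i-1$ points of $\Sigma_{i-1}$ which witness it. These are two points with equal image for each consecutive pair, and one \emph{last point} over $x_l$ with image in $Q_i$. All of them share the coordinates $t_{>i}$ and $\sigma$ with $e$.

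The process stops because levels decrease. Let $E$ be the set of points in the list, without repetitions. Let $X\subset P$ be the set of their $x$-coordinates, and let $V=f(E)$. Then:
\begin{enumerate}
\item The bipartite graph with vertex set $X\sqcup V$ and edge set $E$ is connected.
\item Each $e\in E$ is mapped to some $Q_i$, or has the same image as some $e'\in E$ with $x(e')\ne x(e)$.
\item If $e\in E$ and $t_i(e)<1$, then there is $e'\in E$ with $f(e')\in Q_i$ and $t_{>i}(e')=t_{>i}(e)$.
\end{enumerate}
The first two are clear. For the third, let $e$ be entered at level $j$. If $i\le j$, take the last point of the sequence chosen for $e$ and $i$. If $i=j+1$, take the last point of the sequence with which $e$ was entered. If $i>j+1$, then $e$ shares $t_i,\dots,t_r$ with the point for which that sequence was chosen, and we use descending induction on the level.

It follows from (2) that $X\subset O'$. Indeed, a point of $P\smin O'$ lies in no $Q_i$ and is fixed by all the homeomorphisms $h_{t,\sigma}$. So genericity applies to $E$. If $r=0$, then $E=\{e_0\}$ is an occurrence of a pattern of expected dimension $s+p-n+q_0<0$, which is impossible. Assume now $r\ge1$. By (3) applied to $e_0$, the set $V$ meets each of $Q_0,\dots,Q_r$.

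Next we count time coordinates. A \emph{tail} is a tuple $(t_j(e),\dots,t_r(e))$, where $e\in E$ and $t_j(e)<1$. Let $E'\subset E$ consist of the points mapped to $Q_1\cup\dots\cup Q_{r-1}$. We claim that there are at most $|E|+|E'|$ distinct tails.

Each $e$ has at most one tail which starts at its first coordinate different from $1$. For any other tail of $e$, starting at $j$, let $i<j$ be the largest index with $t_i(e)<1$. Take $e'$ as in (3); it belongs to $E'$. Now $e'$ determines $i$, since the disks $Q_i$ are disjoint. It also determines the tail, which is obtained from $t_{>i}(e')$ by deleting the initial entries equal to $1$. This proves the claim.

Let $\Lambda$ be the affine space of $E$-indexed tuples which have a common $\sigma$ and satisfy the following equations whenever $E$ does: equality of two $x$-coordinates, equality of two tails, and $t_i(e)=1$. It is rational, and
\[
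\dim\Lambda\le s+p|X|+|E|+|E'|.
\]
Label $z\in V$ by $Q_i$ if $z\in Q_i$, and by $N$ if there is no such $i$. Then $E$ is an occurrence of a pattern whose expected dimension is at most
\begin{equation}\label{eqn-count}
s+p|X|-(n-2)|E|+\sum_{z\in V}c_z,
\end{equation}
where $c_z$ is $\dim Q(z)$ minus the number of points of $E\smin E'$ over $z$.

If $z$ has label $N$, then $c_z\le n-2$ by (2). If $z\in Q_i$, then $c_z\le q_i$, and even $c_z\le q_i-1$ when $i=0$ or $i=r$. As $V$ meets every $Q_i$, we get
\[
\sum_{z\in V}c_z\le(n-2)|V|-\sum_{i=0}^r(n-q_i-2)-2.
\]
By (1) we have $|E|\ge|X|+|V|-1$. Hence (\ref{eqn-count}) is at most
\[
s+p-(n-p-2)(|X|-1)-\sum_{i=0}^r(n-q_i-2)-2\ \le\ s-c-1\ <\ 0.
\]
This contradicts genericity.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-disj} for $n\ge5$]
By lemma~\ref{lem-count}, an $(r,\vep)$-controlled family has values in $G_0$ if $\vep$ is small. Lemma~\ref{lem-control} gives an admissible homotopy from $h$ to such a family.
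\end{proof}

\begin{rem}\label{rem-cat}
For $n\ge5$ the smooth analogue of theorem~\ref{thm-disj} follows. If $N$, the disks and the family $h$ are smooth, then lemma~\ref{lem-smooth} approximates our homotopy, relative to $h$, by one which is smooth near $P$. Admissibility is an open condition, and so is membership in $\bigcap_iG_i$. For $n\ge5$ the proof of lemma~\ref{lem-smooth} is equally valid in the PL category, so the PL analogue follows too.
\end{rem}

\subsection{Passage to embeddings}

\begin{proof}[Proof of theorem~\ref{thm-cube}]
This is the reduction of \cite[\S1]{GK15}, carried out with germs so that no normal bundles are needed. Attach an open collar to the free boundary of $M$. For a compact set $K\supset L$ let $F(K)$ be the colimit of $\emb_\partial(U,N)$ over the open neighborhoods $U$ of $K$. Restriction maps between these spaces are Kan fibrations by (B).

Let $P_i$ be the core of $H_i$ and put $K_S=M_\emptyset\cup\bigcup_{i\in S}P_i$. This has arbitrarily small neighborhoods which are isotopy equivalent to the collared $M_S$. So we may replace our cube by $S\mapsto F(K_S)$. View it as a map of $r$-cubes
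\[
F(K_{S\cup\{0\}})\lra F(K_S),\qquad S\subset\{1,\dots,r\}.
\]
By \cite[1.18]{Go92} it is enough to prove the estimate for the cube of fibers determined by each $e\in F(K_{\{1,\dots,r\}})$.

Let $\mathcal E_S$ be the fiber for $S$. It is the subspace of $\mathcal E_\emptyset$ consisting of the germs which map $P_0$ away from $Q_i:=e(P_i)$ for all $i\in S$. Choose a vertex $e'$ of $\mathcal E_\emptyset$. Put $P=e'(P_0)$ and $O=\intr N\smin e(M_\emptyset)$. The map $G\to\mathcal E_\emptyset$ given by $g\mapsto ge'$ is a Kan fibration by (B), and the preimage of $\mathcal E_S$ is $G_S$.

As $e'$ was arbitrary, theorem~\ref{thm-disj} for the disks $Q_1,\dots,Q_r$ shows that the cube $S\mapsto\mathcal E_S$ is $c$-cartesian, where
\[
c=1-q_0+\sum_{i=1}^r(n-q_i-2)=3-n+\sum_{i=0}^r(n-q_i-2).\qedhere
\]
\end{proof}

\section{The Taylor tower and configuration categories}\label{sec-calc}
\subsection{Convergence}
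Let $\man$ be the simplicial category of $m$-manifolds with boundary $L$ and a germ of a collar. Its morphisms are the open embeddings which respect that germ. Let $\disc_k$ be the full subcategory on the objects $L\times[0,1)\,\sqcup\,\uli\ell\times\RR^m$ with $\ell\le k$, where $\uli\ell=\{1,\dots,\ell\}$. For an enriched contravariant functor $F$ from $\man$ to spaces put
\[
T_kF(M)=\rmap_{\disc_k}(\emb_\partial(-,M),F),\qquad T_\infty F=\holim_kT_kF.
\]
The map $F\to T_kF$ is a weak equivalence on $\disc_k$. Moreover $T_kF$ is a homotopy $\mathcal J_k$-sheaf. That is, it has descent for covers by open sets containing $L$ in which every set of at most $k$ points lies in one member. See \cite{BW13}, and \cite[\S5]{KK} for the topological category.

Call $F$ \emph{good} if it takes increasing unions to homotopy limits. The functor $\emb_\partial(-,N)$ is good by (B). A homotopy $\mathcal J_k$-sheaf is good, and it makes the cube $S\mapsto M\smin\bigcup_{i\in S}A_i$ homotopy cartesian for any $k+1$ or more disjoint closed sets $A_i\subset M\smin L$.

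A \emph{$q$-handlebody} is built from a collar on $L$ by attaching finitely many handles of index $\le q$, as usual in order of increasing index, and deleting the free boundary. We write $\hdim(M)\le q$ if $M$ is an increasing union of open subsets which are $q$-handlebodies. For $L=\emptyset$ and $m\ne4$ we always have $\hdim(M)\le m$, by \cite[Essay III]{KS} and \cite[Ch.~9]{FQ}. A $4$-manifold without compact components is smoothable \cite[\S8.2]{FQ}, and so has $\hdim\le3$.

The next proof is the handle induction of \cite[\S2]{GW}, with an addition for closed $4$-manifolds. Fix $k\ge1$ and put
\[
c(q)=k(n-q-2)+1-q=3-n+(k+1)(n-q-2).
\]

\begin{prop}\label{prop-conv}
Let $F$ be a good functor which satisfies the conclusion of theorem~\ref{thm-cube} whenever $r\ge k$. Let $q\le n-3$. Then $F(M)\to T_kF(M)$ is
\begin{itemize}
\item[(i)] $c(q)$-connected if $M$ is a $q$-handlebody;
\item[(ii)] $(c(q)-1)$-connected if $\hdim(M)\le q$, or if $L=\emptyset$ and $m=q$.
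\end{itemize}
\end{prop}

\begin{proof}
(i) Suppose $q=0$, so that $M$ consists of a collar and $\ell$ disks. For $R\subset\uli\ell$ let $M_R$ consist of the collar and the disks in $R$. Let $F^{(j)}$ be the homotopy limit of the $F(M_R)$ with $|R|\le j$. The map $F^{(j)}\to F^{(j-1)}$ is a base change of the product of the maps
\[
F(M_R)\lra\holim_{R'\subsetneq R}F(M_{R'}),\qquad|R|=j.
\]
For $j>k$ it is $c(0)$-connected, and the corresponding map for $T_kF$ is a weak equivalence. Since $F^{(k)}\simeq(T_kF)^{(k)}$, the assertion follows.

Suppose $q>0$. Choose $k+1$ disjoint thickened cocores in each $q$-handle, and let $A_i$ be the union of the $i$-th ones. The cube $S\mapsto F(M\smin\bigcup_{i\in S}A_i)$ is composed of cubes as in theorem~\ref{thm-cube}, each involving $k+1$ handles of index $q$. So it is $c(q)$-cartesian. The same cube for $T_kF$ is homotopy cartesian.

For $S\ne\emptyset$, the manifold $M\smin\bigcup_{i\in S}A_i$ is a $(q-1)$-handlebody. On it the map $F\to T_kF$ has connectivity $c(q-1)=c(q)+k+1$, by induction. The homotopy limit over nonempty $S$ lowers connectivity by at most $k$. This proves (i).

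(ii) A sequential homotopy limit lowers connectivity by at most one. This settles all cases except $m=q=4$. In that case $M$ is an increasing union of open subsets $M'$, each the disjoint union of a closed manifold and a $3$-handlebody. Repeat the argument of (i) for $M'$, letting $A_i$ consist of one flat $4$-disk in each closed component. For $S\ne\emptyset$ the complement has $\hdim\le3$, so that the connectivity there is at least $c(3)-1=c(4)+k$. Hence the map for $M'$ is $c(4)$-connected.
\end{proof}

Theorem~\ref{thm-conv} follows from theorem~\ref{thm-cube} and part (i).

\subsection{Comparison with configuration categories}
Now let $L=\emptyset$. We use the particle model of $\config(M)$ from \cite[\S3]{BW18}, which is defined for topological manifolds. Write $\config(M;k)$ for its truncation at cardinality $k$. The functor
\[
\Phi_k(M)=\rmap_\fin(\config(M;k),\config(N))
\]
is a homotopy $\mathcal J_k$-sheaf. This is \cite[Thm.~3.7]{BW18}; the proof uses only \cite[Prop.~3.5]{BW18}, which is established there for topological manifolds. We have $\Phi\simeq\holim_k\Phi_k$.

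\begin{lem}\label{lem-disks}
For $F=\emb(-,N)$ and for $F=\Phi$, evaluation at the centers of the disks gives a homotopy cartesian square
\[
\xymatrix@R=16pt{
F(\uli\ell\times\RR^m)\ar[r]\ar[d]&\emb(\uli\ell,N)\ar[d]\\
F(\RR^m)^\ell\ar[r]&N^\ell.
}
\]
\end{lem}

\begin{proof}
For embeddings, pass to germs at the centers. The square becomes a strict pullback, and its lower arrow is a fibration.

For $\Phi$ and smooth $N$, the assertion is proved at the end of the proof of \cite[Thm.~5.1]{BW18}, for each truncation $k\ge\ell$. In general let $N'\subset N$ be a disjoint union of charts about the points of a given configuration. By \cite[Cor.~3.6]{BW18}, the map $\config(N')\to\config(N)$ is a right fibration. The configuration of centers is a weakly terminal object of $\config(\uli\ell\times\RR^m)$, and similarly for each $\config(\RR^m)$. Hence the two horizontal homotopy fibers over the given configuration do not change if we replace $N$ by $N'$, which is smooth.
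\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-square}]
Both functors $F$ in lemma~\ref{lem-disks} satisfy $T_1F(\uli\ell\times\RR^m)\simeq F(\RR^m)^\ell$. So the square (\ref{eqn-square}) is homotopy cartesian for $M=\uli\ell\times\RR^m$. It therefore becomes homotopy cartesian for every $M$ after applying $T_\infty$.

It remains to see that $T_\infty$ does not change the four terms, under our hypotheses on $M$. For $\emb(-,N)$ this follows from theorem~\ref{thm-cube} and proposition~\ref{prop-conv}(ii), since $c(q)$ tends to infinity with $k$. That proposition also applies, for all large $k$, to each $\Phi_j$ and to the two lower terms, because these are homotopy sheaves. Finally $T_\infty$ commutes with the homotopy limit of the $\Phi_j$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-main}]
By theorem~\ref{thm-square} it suffices to show that the lower arrow in (\ref{eqn-square}) is a weak equivalence. By the definition of $T_1$ we may take $M=\RR^m$. Comparing homotopy fibers over $N$, as in the proof of lemma~\ref{lem-disks}, we may also take $N=\RR^n$. For $m=0$ both spaces are then contractible. For $n\ge5$ the assertion is \cite[Thm.~1.1]{BW24}. The only other case is $(m,n)=(1,4)$, which is proposition~\ref{prop-stiefel} below.
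\end{proof}

\section{Dimension four}\label{sec-four}
\subsection{Disjunction for arcs}\label{subsec-fourdisj}
Proposition~\ref{prop-gp} is not available for $n=4$. Instead we smooth the whole family near $P$, which follows the strategy of \cite{KK} in higher dimensions. We use two theorems of Quinn \cite{Qu}, \cite[\S\S8.1--8.2]{FQ}. Connected noncompact $4$-manifolds are smoothable. A topological handle of index $0$ or $1$ in a smooth $4$-manifold, smooth near its attaching region, can be made smooth near its core by a compactly supported isotopy relative to that region.

\begin{proof}[Proof of theorem~\ref{thm-disj} for $n=4$]
We have $p=1$. Let $h$ be an admissible family with $s\le c$. We may assume that $N$ is connected. Delete a point close to $\partial P$ which lies outside the disks and outside the support of $h$. Then $N$ has a smooth structure. By straightening handles, we can choose it so that the $Q_i$ are smooth and the chart of $P$ is smooth near $\partial P$.

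By straightening once more, the germ along $P$ of one member of $h$ is isotopic to a smooth germ, relative to a neighborhood of $\partial P$. The parameter space is contractible, so the whole family of germs is homotopic to a constant smooth one. Apply lemma~\ref{lem-smooth} with $(C,C_0)=(P,\partial P)$. After an arbitrarily small homotopy in $G$, the family $h$ restricts to a smooth family of smooth embeddings of $P$.

Choose a compact smooth codimension zero submanifold $N_1\subset O$ whose interior contains the support of $h$ and the sets $P\cap Q_i$, and whose boundary is transverse to $P$ and the $Q_i$. By \cite[Thm.~A]{GK15}, the cube of spaces of smooth embeddings
\[
P\cap N_1\lra N_1\smin\textstyle\bigcup_{i\in S}Q_i,
\]
fixed near the boundary, is $c$-cartesian. This gives the required deformation of the restriction of $h$ to $P$. By smooth isotopy extension it comes from a deformation of $h$.
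\end{proof}

\subsection{The Euclidean case}
Put $X=\emb(\RR,\RR^4)$ and $X'=\rmap_\fin(\config(\RR),\config(\RR^4))$.

\begin{prop}\label{prop-stiefel}
The map $X\to X'$ is a weak equivalence.
\end{prop}

\begin{proof}
We adapt the proof of \cite[Thm.~1.6]{BW18}, with theorem~\ref{thm-conv} in place of Lashof's smoothing theory. Write $\emb^s$ for smooth embeddings and $\imap$ for injective continuous maps. There is a commutative diagram
\[
\xymatrix@R=16pt{
\emb^s_\partial(D^1,D^4)\ar[r]\ar[d]&\emb_\partial(D^1,D^4)\ar[r]\ar[d]&\imap_\partial(D^1,D^4)\ar[d]\\
\Omega S^3\ar[r]&\Omega X\ar[r]&\Omega X'
}
\]
whose first two vertical arrows are the maps to $T_1$. By \cite[Thm.~10.2]{BW18} the outer rectangle is homotopy cartesian, and its upper right term is contractible.

The left square is homotopy cartesian too. To see this, regard its terms as functors on smooth $1$-manifolds with boundary $S^0$. On a collar together with finitely many open intervals the square is homotopy cartesian, by lemma~\ref{lem-disks} and its smooth analogue. Applying $T_\infty$ does not change its terms, by \cite{GW,GK15} and theorem~\ref{thm-conv}. (In dimension one the smooth and topological versions of $\man$ are equivalent.)

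Next, $\emb_\partial(D^1,D^4)$ is contractible. It is connected: a locally flat arc has a normal bundle extending the standard one near its ends \cite[\S9.3]{FQ}, so it can be straightened, and smooth arcs in $D^4$ are unknotted. By (B) it is then the base of a fibration whose total space is the group of homeomorphisms of $D^4$ relative to the boundary. The fiber is the subgroup fixing $D^1$. Both groups are contractible by the Alexander trick.

By theorem~\ref{thm-conv} the middle vertical arrow is $1$-connected, so $\Omega X$ is connected. Comparing vertical homotopy fibers over the base points, we find that $\Omega^2X\to\Omega^2X'$ is a weak equivalence. The space $X$ is connected, by local flatness and the straightening of $0$-handles. Thus $X$ is simply connected. So is $X'\simeq\rmap(E_1,E_4)$, because $\rmap(E_m,E_{m+d})$ is $(d-1)$-connected for $d\ge2$ by \cite{GoW}. The proposition follows.
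\end{proof}

\appendix
\section{A smoothing lemma}
Call a family of open embeddings between smooth manifolds \emph{regular} near a subset if, on a neighborhood of that subset, it is a smooth family of smooth embeddings. For $n\ge5$ the following is a form of the Kirby--Siebenmann theorem that sliced concordance implies isotopy. For $n=4$ the proof uses the insensitivity of embedding calculus to smooth structures, an idea of Knudsen and Kupers \cite{KnK}.

\begin{lem}\label{lem-smooth}
Let $N$ be a smooth $n$-manifold, let $U\subset\RR^n$ be open, and let $C_0\subset C\subset U$ be compact polyhedra. Suppose that $n\ge5$, or that $n=4$ and $\dim C\le1$. Let $\phi_b^u\co U\to N$ be a family of open embeddings, with $(b,u)\in B\times I$. Assume that it is regular near $C_0$, and that $\phi^0$ is regular near $C$.

Then there are arbitrarily small families of isotopies $\theta^u_b$, with compact support in a prescribed neighborhood of $C\smin C_0$, such that $\phi_b^u\theta_b^u$ is regular near $C$.
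\end{lem}

\begin{proof}
Write $D=B\times I$ and $D_0=B\times0$, and denote the family by $(\phi_y)_{y\in D}$. Triangulate $(C,C_0)$ finely, and suppose that $\phi$ is already regular near the $(j-1)$-skeleton. For each $j$-simplex not in $C_0$ choose a thin smooth handle $H=D^j\times D^{n-j}$, whose core is the simplex minus a narrow collar. We can arrange that the handles are disjoint from each other, from $C_0$ and from the rest of the $j$-skeleton, and that $\phi$ is regular near $\partial D^j\times D^{n-j}$.

It suffices to find, for each handle, a regular family of embeddings $\psi_y$ of a neighborhood of the core into $\phi_y(D^j\times\intr D^{n-j})$, which agrees with $\phi$ over $D_0$ and near the boundary of the core. For then (B), applied to $\phi_y^{-1}\psi_y$, gives isotopies supported in $\intr H$ which make $\phi$ regular near the core. The composite of these isotopies for $j=0,\dots,n$ is small because the handles are small.

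\smallskip
\emph{The case $n\ge5$.} The projection
\[
\{(y,z)\in D\times N\mid z\in\phi_y(D^j\times\intr D^{n-j})\}\lra D
\]
is a smooth submersion. It has a topological trivialization $\phi$, which is smooth over $D_0$ and near the fiberwise boundary. Since $n\ne4$, it has a smooth trivialization $\psi$ which agrees with $\phi$ over $D_0$ and near the fiberwise boundary \cite[Essay II, \S\S1--2]{KS}.

\smallskip
\emph{The case $n=4$.} By smooth isotopy extension it is enough to construct $\psi$ on the core. For $j=0$, approximate $y\mapsto\phi_y(0)$ by a smooth map. Let $j=1$. After composing with a smooth family of diffeomorphisms of $N$, we may assume that $\phi_y$ is independent of $y$ near $\partial D^1\times D^3$.

Let $Z$ be the space of smooth embeddings $D^1\to N$ which agree with $\phi$ on a fixed small collar of $\partial D^1$. Let $Z_y\subset Z$ consist of those which take $\intr D^1$ into $H_y=\phi_y(\intr H)$. The union of the $\{y\}\times Z_y$ is open in $D\times Z$. We have to extend its given section over $D_0$ to a continuous section over $D$. Such a section can then be approximated by a smooth one.

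Fix $y_0\in D$ and put $H'=\phi_{y_0}(\intr(D^1\times\frac12D^3))$. Let $Z'\subset Z$ be the corresponding space of arcs. For $y$ near $y_0$ we have $H'\subset H_y$. Both manifolds are homeomorphic to $\RR^4$. So the inclusion induces weak equivalences on all spaces of ordered configurations with nonzero tangent vectors, and hence on the smooth Taylor towers for arcs. These converge \cite{GW,GK15}. Therefore $Z'\to Z_y$ is a weak equivalence.

Subdivide $D$ into cubes $D'$ so small that one such $Z'$ serves for all $y\in D'$, and fill them in lexicographic order. At each step we are given a section $s$ over a union of faces $J\subset D'$, and there is a retraction $\varrho\co D'\to J$. Consider the space of pairs $(y,\gamma)$, where $y\in J$ and $\gamma$ is a path in $Z_y$ from $s(y)$ to a point of $Z'$. It is open in the total space of a fibration over $J$, so its projection to $J$ is a microfibration. Its fibers are weakly contractible. By \cite[Lemma 2.2]{We} the projection is a Serre fibration, and so it has a section $y\mapsto\gamma_y$.

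Let $\mu\co D'\to I$ be $0$ on $J$ and $1$ outside a neighborhood of $J$. If that neighborhood is small enough, then $y\mapsto\gamma_{\varrho(y)}(\mu(y))$ is a section over $D'$ which extends $s$.
\end{proof}

\end{document}
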